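# Global Forms of Sequential Proofs: Polynomial Space from EPR Pairs and Three Classical Bits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study interactive proofs in which the verifier's questions are halves of EPR pairs and the prover's answers are short. When the question consists of classical random bits, one short answer adds nothing to the power of a quantum verifier. In this paper, we show that with EPR pairs, one classical answer from an alphabet of five symbols suffices for all of PSPACE, with perfect completeness and an inverse-polynomial gap. It follows that the two-message classes qc-QAM, qq-QAM and QIP(2) equal PSPACE, and that optimally discriminating five quantum states is PSPACE-complete.

We then show that the small gap is necessary. We extend the dilatable global entropy of Farina, Kroer, and Sandholm to quantum provers. This gives a quantum algorithm that estimates the value of any such protocol of size $n$, with any number of rounds and $\ell$ answer qubits, to error $\epsilon$ in time $\mathrm{poly}(n)\exp((\ell/\epsilon)^{O(1)})$. Unless PSPACE has subexponential-time quantum algorithms, the exponential dependence on each of $\ell$ and $1/\epsilon$ is unavoidable.

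## 1. Introduction

Interactive proofs capture PSPACE (Shamir 1992), but the known classical protocols use polynomially many rounds and long answers. Quantum communication reduces the interaction to three messages (Watrous 2003, Kitaev and Watrous 2000), without taking the model beyond PSPACE (Jain et al. 2011). The two-message class QIP(2) is contained in PSPACE (Jain et al. 2009), and determining its power is a long-standing question (see Vidick and Watrous 2016). Kobayashi et al. (2019) isolated its public-coin subclasses, in which the question consists of halves of EPR pairs. They are called qc-QAM when the answer is classical, and qq-QAM when it is quantum.

A second resource is the length of the answer. Classically, *laconic* provers are weak. If a language has a constant-round proof with $O(\log n)$ answer bits, then its complement is in AM (Goldreich et al. 2002). Beigi et al. (2011) showed that a classical random question followed by $O(\log n)$ answer qubits yields only BQP. Their result does not cover quantum questions. Hu and Liu (2026) recently studied that case. For one round of EPR questions and sufficiently short classical answers, they estimate the value by combining matrix multiplicative weights with singular value transformation. These results all point toward laconic provers being far weaker than unrestricted ones.

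In this paper, we show that with EPR questions they are not weaker at all, if the gap may be inverse-polynomial. Every language in PSPACE has a proof in which the verifier sends halves of EPR pairs and the prover returns *one of five classical symbols* (Theorem 3). The proof has perfect completeness, and parallel repetition makes its soundness error exponentially small. Hence qc-QAM = qq-QAM = QIP(2) = PSPACE.

Our construction resembles an idea from game solving. A sequential strategy can be described *locally*, by conditional distributions, or *globally*, by reach probabilities in the unit cube. Farina et al. (2021) used flow conservation to rewrite a local regularizer as a global one, with weights that grow only additively with depth. We give a global description of the prover's strategy in the protocol of Shen (1992). All of its rounds become one statement, namely that a certain hypergraph has an exact cover, and additively growing weights refute that statement on no-instances. One measurement on EPR pairs can then test it.

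Our second result uses the dilatable global entropy. We show that the identity of Farina et al. holds for quantum provers, and obtain an algorithm whose number of iterations does not depend on the length of the questions. It estimates the value of an $m$-round protocol with $\ell$ answer qubits in quantum time $\mathrm{poly}(n)\exp(O(m^6\ell^2/\epsilon^6))$ (Theorem 5). What this adds to the approach of Hu and Liu is the treatment of many rounds and of quantum answers.

Several ingredients are borrowed. Comparing adjacent steps of a long protocol within one round goes back to two-prover proofs for PSPACE (Cai et al. 1994, Ito et al. 2009). Wehner (2006) replaced two provers by one question in superposition. Our honest prover steers the verifier's state as in Hughston et al. (1993). The penalty and rounding steps in Section 6 follow Gutoski and Wu (2013).

#### Paper Outline

Sections 2 and 3 give background, and can be skimmed by readers who know these areas. Section 4 constructs the global form of Shen's protocol. Section 5 tests it with EPR pairs and derives the consequences. Section 6 develops the quantum global entropy and the algorithm.

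## 2. Preliminaries on Quantum Public-Coin Proofs

We write $\langle X,Y\rangle=\operatorname{Tr}(XY)$ for Hermitian operators, $\|X\|$ for the operator norm, and $\|X\|_1$ for the trace norm. The symbol $\overline{\operatorname{tr}}$ denotes the trace divided by the dimension. Logarithms are natural. We use standard matrix inequalities and Uhlmann's theorem as found in Watrous (2018).

**Definition 1 (Quantum public-coin protocol).** In round $j=1,\dots,m$, the verifier prepares EPR pairs, keeps one half of each in a register $R_j$ of dimension $N_j$, and sends the other halves. The prover returns a register $C_j$ of dimension $c_j=2^{\ell_j}\ge2$. Finally, the verifier runs a circuit on all of its registers and accepts or rejects. The *value* $\mathrm{val}$ is the largest acceptance probability over all provers. The *answer length* is $\ell=\sum_j\ell_j$, and the *size* $n$ is the total number of qubits and gates.

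A language has such a proof if a protocol can be generated in polynomial time from the input, with value at least $c$ on yes-instances and at most $s$ on no-instances. The *gap* is $c-s$. Every language with a quantum interactive proof of inverse-polynomial gap is in PSPACE (Kitaev and Watrous 2000, Jain et al. 2011).

Suppose that there is one round and that the answer is a classical symbol $a$. Let $A_a$ be the verifier's acceptance operator on $R_1$ upon receiving $a$. A prover who applies the measurement $\{M_a^\top\}$ is accepted with probability $\sum_a\overline{\operatorname{tr}}(M_aA_a)$. Therefore

$$
\mathrm{val}=\max\Big\{\sum_a\overline{\operatorname{tr}}(M_aA_a):\ M_a\succeq0,\ \sum_aM_a=I\Big\}. \tag{1}
$$

In particular,

$$
Y\succeq A_a\ \text{ for all } a\quad\Longrightarrow\quad \mathrm{val}\le\overline{\operatorname{tr}}\,Y. \tag{2}
$$

## 3. Preliminaries on Sequential Decision Spaces

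In a decision tree, let $x_{ja}$ be the probability that a player's own choices lead to decision point $j$ and select action $a$. Let $p_j$ be the player's last move before $j$, with $x_{p_j}=1$ if there is none. The strategies are the nonnegative solutions of the flow constraints $\sum_ax_{ja}=x_{p_j}$.

The dilated entropy (Hoda et al. 2010) is a weighted sum of conditional entropies. Farina et al. (2021) observed that, on the flow constraints,

$$
\sum_j\gamma_j\sum_ax_{ja}\log\frac{x_{ja}}{x_{p_j}}
=\sum_{j,a}\Big(\gamma_j-\sum_{j':\,p_{j'}=ja}\gamma_{j'}\Big)x_{ja}\log x_{ja}. \tag{3}
$$

The right-hand side is a *global* entropy, in which no coordinate is conditioned on another. Its coefficients are all at least one under the additive recursion $\gamma_j=1+\max_a\sum_{j':p_{j'}=ja}\gamma_{j'}$. Earlier analyses of the left-hand side doubled the weights at every level.

## 4. The Global Form of an Interactive Proof

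### 4.1. Preliminaries on Arithmetization

Deciding the truth of a prenex quantified CNF formula is PSPACE-complete. We may assume that every variable occurs at most three times. To arrange this, replace the occurrences of each variable $x$ by new innermost existential variables $x^1,\dots,x^k$, and add the implications $x\to x^1\to\dots\to x^k\to x$.

Fix such a formula with $d$ variables. Let $L$ be the smallest power of two that is at least $d(d+1)$, and let $\mathbb F$ be the field with $q=8L$ elements. Represent the literals by $x$ and $1-x$, and a clause with literals $z_i$ by $1-\prod_i(1-z_i)$. Let $f_L:\mathbb F^d\to\mathbb F$ be the product over all clauses. It has degree at most three in each variable and can be evaluated in polynomial time.

Following Shen (1992), we define $f_{L-1},\dots,f_0$ by rules of the form

$$
f_{i-1}(r)=\omega_i\big(f_i(r[k_i\to0]),\ f_i(r[k_i\to1]),\ r_{k_i}\big). \tag{4}
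$$

Here $r[k\to t]$ is $r$ with its $k$-th coordinate replaced by $t$. The function $\omega_i(a,b,t)$ is one of the following:

- $ab$, for a universal quantifier;
- $1-(1-a)(1-b)$, for an existential quantifier;
- $(1-t)a+tb$, for a linearization.

We process the quantifiers from the innermost outward, linearizing all $d$ variables before each one. Extra linearizations bring the number of steps to $L$.

A linearization preserves Boolean values, makes one variable linear, and raises no other degree. Quantifiers are applied only to multilinear polynomials. Hence every $f_i$ has degree at most three in each variable. The polynomial $f_0$ is the constant $1$ if the formula is true, and the constant $0$ otherwise.

### 4.2. The Claim Hypergraph

In Shen's protocol, the prover enters step $i$ with a claim "$f_{i-1}(r)=v$". It supplies a cubic polynomial for the restriction of $f_i$ to a line through $r$, and the verifier moves to a random point of that line.

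We can take $r$ to be uniform at every step. The reach probabilities of claims, multiplied by $q^d$, then lie in the unit cube. In the cube, the flow constraint $x^{\rm in}=x^{\rm out}$ holds exactly when some $s\ge0$ satisfies $x^{\rm in}+s=x^{\rm out}+s=1$. So all the flow constraints together say that one nonnegative combination equals the all-ones vector. This suggests the following definition.

**Definition 2 (Claim hypergraph).** The vertex set is

$$
U=\{1,\dots,L\}\times\{0,1\}\times\mathbb F^d\times\mathbb F,\qquad N=|U|=2Lq^{d+1}.
$$

The vertex $(i,b,r,v)$ stands for the claim $f_{i-1+b}(r)=v$. We call it *true* or *false* accordingly. There are three kinds of edges.

- *Step edges.* For a step $i$, a line $\lambda\subseteq\mathbb F^d$ parallel to axis $k_i$, and a univariate polynomial $g$ of degree at most three, set
$$
e(i,\lambda,g)=\{(i,b,r,v_g(i,b,r)):\ b\in\{0,1\},\ r\in\lambda\},
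$$
where $v_g(i,0,r)=\omega_i(g(0),g(1),r_{k_i})$ and $v_g(i,1,r)=g(r_{k_i})$. For $i=L$, we include this edge only when $g$ is the restriction of $f_L$ to $\lambda$.
- *Links.* These are the pairs $\{(i,1,r,v),(i+1,0,r,v)\}$ with $i<L$.
- *Singletons.* These are $\{(1,0,r,v)\}$ for $v\ne1$, and $\{(L,1,r,v)\}$ for all $v$.

We call a step edge *honest* if $g$ is the restriction of $f_i$ to $\lambda$. By (4), all vertices of an honest edge are true.

**Completeness.** The honest strategy, together with its slack, covers every vertex once.

**Theorem 1.** *If the formula is true, then some set of edges partitions $U$.*

*Proof.* For each $i$, the lines parallel to axis $k_i$ partition $\mathbb F^d$. So the honest step edges partition the true vertices.

The two vertices of a link make the same claim. The links with false claims therefore cover all false vertices exactly once, except those of the forms $(1,0,r,v)$ and $(L,1,r,v)$. Since $f_0=1$, each of these remaining false vertices is a singleton edge. ∎

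**Soundness.** For a false formula, we give a linear functional that separates the all-ones vector from all the edges. Its weights $w_i=1+i/L$ grow additively with depth, and they cancel along the flow constraints.

**Theorem 2.** *If the formula is false, then there is a function $y:U\to[-2,2]$ such that*

$$
\sum_{u\in e}y(u)\ge0\ \text{ for every edge } e,
\qquad\text{and}\qquad
\frac1N\sum_{u\in U}y(u)=-\frac1{2Lq}.
$$

*Proof.* Set $y=0$ on true vertices and on vertices that form singleton edges. On all other vertices, set

$$
y(i,0,r,v)=-w_{i-1},\qquad y(i,1,r,v)=w_i .
$$

The sum of $y$ is zero on every singleton, every link, and every honest step edge.

Consider a dishonest step edge $e(i,\lambda,g)$. Then $i<L$, so none of its vertices with $b=1$ is a singleton edge. The polynomial $g$ agrees with $f_i$ on at most three points of $\lambda$. Hence the sum on this edge is at least

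$$
(q-3)w_i-q\,w_{i-1}=\frac qL-3w_i\ge8-6>0.
$$

Finally, the links are pairwise disjoint. The only vertices outside all links and singletons are the $q^d$ vertices $(1,0,r,1)$. They are false because $f_0=0$, and each has weight $-1$. The total is therefore $-q^d$. ∎

## 5. Testing the Global Form with EPR Pairs

A classical verifier could ask for an edge through a random vertex. However, it could not check that the prover would name the same edge at that edge's other vertices. A quantum verifier can demand that its own state be steered to a superposition over the whole edge.

### 5.1. Flat Projectors

**Definition 3 (Flat projector).** A vector is *flat* on a set $e$ if it has the form $|e|^{-1/2}\sum_{u\in e}\pm|u\rangle$. A *flat projector* is the orthogonal projector onto the span of a family of flat vectors with pairwise disjoint supports. These supports are its *blocks*. The family may be empty.

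**Lemma 1.** *Let $\Pi_1,\dots,\Pi_K$ be flat projectors on $\mathbb C^V$. Suppose that $y:V\to[-2,2]$ has nonnegative sum on every block of every $\Pi_a$, and has mean $-\mu<0$. Then there is an operator $Y$ with $Y\succeq\Pi_a$ for all $a$, and*

$$
\overline{\operatorname{tr}}\,Y\le1-\mu^2/32 .
$$

*Proof.* Let $\kappa=\mu/16\le1/8$, and let $Y$ be diagonal with entries $Y_u=(1-\kappa y(u))^{-1}>0$. If $\phi$ is flat on a block $e$, then for every vector $\psi$ the Cauchy–Schwarz inequality gives

$$
|\langle\phi|\psi\rangle|^2
\le\Big(\frac1{|e|}\sum_{u\in e}\big(1-\kappa y(u)\big)\Big)\sum_{u\in e}Y_u|\psi_u|^2
\le\sum_{u\in e}Y_u|\psi_u|^2 .
$$

Summing over the disjoint blocks of $\Pi_a$ shows that $\Pi_a\preceq Y$. Since $(1-x)^{-1}\le1+x+2x^2$ for $|x|\le1/2$, we also have

$$
\overline{\operatorname{tr}}\,Y\le1-\kappa\mu+8\kappa^2=1-\mu^2/32. \qquad ∎
$$

### 5.2. Answers of Logarithmic Length

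Since $N$ is a power of two, we identify $U$ with the set of strings of $\log_2N$ bits. We give each edge $e$ a *color* and an orthonormal basis $\{|e,z\rangle\}_z$ of $\mathbb C^e$ that consists of flat vectors.

- The step edge $e=e(i,\lambda,g)$ has color $g$. Viewing $(b,r_{k_i})$ as a bit string, for $z\in\{0,1\}^{1+\log_2q}$ we set
$$
|e,z\rangle=\frac1{\sqrt{2q}}\sum_{b\in\{0,1\}}\sum_{r\in\lambda}(-1)^{z\cdot(b,r_{k_i})}\,|i,b,r,v_g(i,b,r)\rangle .
$$
- All links share one further color. The basis of a link consists of the normalized sum and difference of its two vertices.
- All singletons share one last color, and have the obvious basis.

Edges of the same color are pairwise disjoint. For step edges, this holds because distinct pairs $(i,\lambda)$ give disjoint edges.

A *label* is a pair $a=(\text{color},z)$. Let $\Pi_a$ be the sum of $|e,z\rangle\langle e,z|$ over all edges of that color. This is a flat projector whose blocks are edges. There are $2q^5+3$ labels. We pad the list with zero projectors to length $K=4q^5$, which is a power of two.

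**Proposition 1.** *Given $a$, a test with acceptance operator $\Pi_a$ can be implemented exactly by a circuit of Hadamard, Toffoli and NOT gates that is generated in polynomial time. If the formula is true, then there are operators $0\preceq M_a\preceq\Pi_a$ with $\sum_aM_a=I$.*

*Proof.* For a label $(g,z)$, the test proceeds as follows.

1. Subtract $v_g(i,b,r)$ from the last register.
2. Controlled on $i$, swap coordinate $k_i$ of $r$ into the first position.
3. Apply Hadamard gates to $b$ and to that first coordinate, and measure all registers.

The test accepts if the last register is zero and the transformed bits equal $z$. When $i=L$, it also requires that $g$ be the restriction of $f_L$ to the line specified by the other coordinates. Four evaluations of $f_L$ decide this. Steps 1 and 2 are reversible classical computations, and the accepted basis states are exactly the images of the vectors $|e,z\rangle$ of color $g$.

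A link label is tested by cyclically relabeling the pairs $(i,b)$ so that linked vertices differ in one bit, applying a Hadamard gate to that bit, and measuring. The two unlinked layers are rejected. The singleton label is a classical test.

For the second statement, take the partition from Theorem 1. The vectors $|e,z\rangle$, with $e$ in that partition, form an orthonormal basis of $\mathbb C^U$. Let $M_a$ be the projector onto the span of those with label $a$. ∎

By (1), (2), Theorem 2 and Lemma 1, this is already a proof system for PSPACE with inverse-polynomial gap. The prover sends a label, which has logarithmic length.

### 5.3. Answers from Five Symbols

The constraint $\sum_aM_a=I$ is itself a sequential decision space: the prover hands out the identity one label at a time. We put it in global form too, by giving each partial sum its own position in a clock register.

**Theorem 3.** *Every language in PSPACE has a one-round quantum public-coin proof in which the answer is one of five classical symbols. The value is $1$ on yes-instances and at most $1-1/\mathrm{poly}(n)$ on no-instances.*

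*Proof.* Number the labels $1,\dots,K$. The verifier's register is $\mathbb C^{2K}\otimes\mathbb C^U$, and it is maximally entangled with the question. For a clock position $p<2K$, let $P_p^\pm$ be the projector onto $(|p\rangle\pm|p+1\rangle)/\sqrt2$. The five acceptance operators are

$$
\Pi'_{\mathrm{odd},\pm}=\sum_{j<K}P^\pm_{2j-1}\otimes I,
\qquad
\Pi'_{\mathrm{even},\pm}=\sum_{j<K}P^\pm_{2j}\otimes I,
$$

$$
\Pi'_\star=\sum_{j\le K}|2j-1\rangle\langle2j-1|\otimes\Pi_j+|2K\rangle\langle2K|\otimes I .
$$

All five are flat projectors. The first four are tested like links. The fifth is tested by measuring the clock and applying Proposition 1.

*Completeness.* Take $M_1,\dots,M_K$ from Proposition 1 and let $B_j=M_1+\dots+M_j$. Thus $B_0=0$, $B_K=I$, and $0\preceq B_j\preceq I$. Define

$$
M'_{\mathrm{odd},\pm}=\sum_{j<K}P^\pm_{2j-1}\otimes(I-B_j),
\qquad
M'_{\mathrm{even},\pm}=\sum_{j<K}P^\pm_{2j}\otimes B_j,
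$$

$$
M'_\star=\sum_{j\le K}|2j-1\rangle\langle2j-1|\otimes M_j+|2K\rangle\langle2K|\otimes I .
$$

Since $P_p^++P_p^-=|p\rangle\langle p|+|p+1\rangle\langle p+1|$, the sum of these five operators is block diagonal in the clock. Its blocks are as follows:

- at position $2j-1$, it is $(I-B_j)+B_{j-1}+M_j=I$;
- at position $2j$ with $j<K$, it is $(I-B_j)+B_j=I$;
- at position $2K$, it is $I$.

So they form a measurement. The range of each $M'_a$ lies in the range of $\Pi'_a$. Hence $\sum_a\overline{\operatorname{tr}}(M'_a\Pi'_a)=1$.

*Soundness.* Take $y$ from Theorem 2. Set $y'(p,u)=(-1)^{p+1}y(u)$ for $p<2K$, and $y'(2K,u)=0$.

A block of one of the first four projectors has the form $\{(p,u),(p+1,u)\}$ with $p+1<2K$, so $y'$ sums to zero on it. A block of $\Pi'_\star$ is either $\{2j-1\}\times e$ for an edge $e$, or $\{(2K,u)\}$. In both cases the sum is nonnegative.

Moreover, $\sum_py'(p,u)=y(u)$. The mean of $y'$ is thus $-\mu$, where $\mu=1/(4KLq)=1/(16Lq^6)$. Lemma 1 and (2) give

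$$
\mathrm{val}\le1-\frac{1}{2^{13}L^2q^{12}} .
$$

Both $L$ and $q$ are $O(d^2)$, which completes the proof. ∎

### 5.4. Consequences

**Corollary 1.** *qc-QAM = qq-QAM = QIP(2) = PSPACE, even with perfect completeness and exponentially small soundness error.*

*Proof.* Run $k$ copies of the protocol in parallel, and accept if all of them accept. Completeness is preserved. On a no-instance, the operator $Y$ from Lemma 1 satisfies

$$
\Pi'_{a_1}\otimes\dots\otimes\Pi'_{a_k}\preceq Y^{\otimes k}.
$$

By (2), the value is at most $(\overline{\operatorname{tr}}\,Y)^k$, which is exponentially small for a suitable polynomial $k$. Hence PSPACE ⊆ qc-QAM. The inclusions qc-QAM ⊆ qq-QAM ⊆ QIP(2) hold by definition, and QIP(2) ⊆ PSPACE was recalled in Section 2. ∎

**Corollary 2.** *The following promise problem is PSPACE-complete. We are given circuits that prepare five mixed states, and thresholds $c>s$ with $\lceil 1/(c-s)\rceil$ written in unary. We must decide whether the optimal probability of identifying a uniformly chosen state from one copy is at least $c$ or at most $s$.*

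*Proof.* The task is a two-message protocol, so the problem is in PSPACE.

For hardness, prepare state $a$ by applying the test $\Pi'_a$ to one half of a maximally entangled state. Output the other half if the test accepts, and otherwise output an orthogonal flag that reveals $a$. The projectors are real, so the accepted part of the output is $\Pi'_a/(2KN)$. By (1), the optimal success probability is

$$
\frac15\Big(\mathrm{val}+5-\sum_a\overline{\operatorname{tr}}\,\Pi'_a\Big).
$$

The ranks of the five projectors sum to $(4K-3)N+\sum_e|e|$. This number is computable in polynomial time from Definition 2, so the thresholds can be set using Theorem 3. ∎

**Remark 1.** Gutoski and Wu (2013) ask whether PSPACE is contained in the classical class DIP(1,2). There, a yes-prover sends one message, the verifier then exchanges one round with a no-prover, and an inverse-polynomial gap is allowed. The claim hypergraph shows that it is.

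The yes-prover names an edge $e$. The verifier shows the no-prover a uniform vertex $u$ of either $e$ or $U$, chosen by a fair coin, and the no-prover wins by guessing the coin. On a yes-instance, the yes-prover draws $e$ from the partition with probability $|e|/N$, so the no-prover wins with probability $1/2$. On a no-instance, the no-prover guesses "$e$" with probability $1/2+y(u)/4$, and wins with probability at least $1/2+1/(16Lq)$.

## 6. The Dilatable Global Entropy for Quantum Provers

We now return to general protocols as in Definition 1, and show that their power requires long answers or a small gap.

Let $\mathcal H_j=R_1C_1\cdots R_jC_j$ have dimension $D_j$, with $D_0=1$. Let $0\preceq A\preceq I$ be the acceptance operator on $\mathcal H_m$. For a tuple $\tau=(\tau_1,\dots,\tau_m)$ of positive semidefinite operators on these spaces, put $\tau_0=1$ and define the *flow defects*

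$$
\Delta_j(\tau)=\operatorname{Tr}_{C_j}\tau_j-\tau_{j-1}\otimes I_{R_j}/N_j,
\qquad
P(\tau)=\sum_{j=1}^m\|\Delta_j(\tau)\|_1 .
$$

Let $\mathcal Q$ be the set of tuples with $P=0$. These are exactly the sequences of verifier states that a prover can produce (Gutoski and Watrous 2007). Hence $\mathrm{val}=\max_{\rho\in\mathcal Q}\langle A,\rho_m\rangle$.

### 6.1. The Regularizer

**Definition 4 (Quantum global entropy).** We set $\tilde\varphi(\tau)=\sum_{j=1}^m\operatorname{Tr}\big(\tau_j\log(D_j\tau_j)\big)$.

**Dilatability and diameter.** The global form leads to updates by matrix exponentials. The following analogue of (3) shows that its range on $\mathcal Q$ does not depend on the questions. Write $S$ for the von Neumann entropy, and let $S_j(\rho)=S(\rho_j)-S(\operatorname{Tr}_{C_j}\rho_j)$ be the conditional entropy of the $j$-th answer.

**Theorem 4.** *Let $\gamma_m=1$ and $\gamma_j=1+\gamma_{j+1}$. For every $\rho\in\mathcal Q$,*

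$$
\tilde\varphi(\rho)=\sum_{j=1}^m\gamma_j\big(\log c_j-S_j(\rho)\big)\le2m\ell .
$$

*Proof.* The flow constraint gives $S(\rho_j)=S_j(\rho)+S(\rho_{j-1})+\log N_j$. Since $D_j=D_{j-1}N_jc_j$, it follows that

$$
\log D_j-S(\rho_j)=\big(\log D_{j-1}-S(\rho_{j-1})\big)+\big(\log c_j-S_j(\rho)\big).
$$

Unrolling this recursion and summing over $j$ counts the $j$-th conditional term $m-j+1=\gamma_j$ times. The bound follows from $\gamma_j\le m$ and the Araki–Lieb inequality $S_j(\rho)\ge-\log c_j$. ∎

This diameter will appear in the exponent of the running time. Weights that doubled at every round would make the bound doubly exponential in $m$.

**Rounding.** Our iterates will leave $\mathcal Q$. The next lemma is an unnormalized version of the rounding argument of Gutoski and Wu (2013).

**Lemma 2.** *For every positive semidefinite tuple $\tau$ and every $\theta\in(0,1]$,*

$$
\langle A,\tau_m\rangle\le\mathrm{val}+\theta+\frac{2m}{\theta}P(\tau).
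$$

*Proof.* Let $b(\rho,\tau)$ be the Bures distance, that is, the least Euclidean distance between purifications of $\rho$ and $\tau$. It is a metric on positive semidefinite operators, and $b(\rho,\tau)^2\le\|\rho-\tau\|_1$.

We construct $\rho\in\mathcal Q$ inductively, starting from $\rho_0=1$. Given $\rho_{j-1}$, the triangle inequality yields

$$
b\big(\rho_{j-1}\otimes I/N_j,\ \operatorname{Tr}_{C_j}\tau_j\big)\le b(\rho_{j-1},\tau_{j-1})+\|\Delta_j(\tau)\|_1^{1/2}.
$$

A purification of $\tau_j$ also purifies $\operatorname{Tr}_{C_j}\tau_j$. By Uhlmann's theorem, some purification of $\rho_{j-1}\otimes I/N_j$ lies within the above distance of it. Let $\rho_j$ be the reduced state of that purification on $\mathcal H_j$. It satisfies the flow constraint.

At the end, $b:=b(\rho_m,\tau_m)\le\sum_j\|\Delta_j(\tau)\|_1^{1/2}$, so $b^2\le mP(\tau)$. Applying the contraction $A^{1/2}$ to closest purifications gives

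$$
\langle A,\tau_m\rangle\le(\sqrt{\mathrm{val}}+b)^2\le\mathrm{val}+2b+b^2\le\mathrm{val}+\theta+2b^2/\theta. \qquad ∎
$$

### 6.2. The Iteration

Let $E_X$ denote the partial trace over a register $X$, divided by $\dim X$. For $\theta\in(0,1]$, set

$$
\Lambda=\frac{20m}\theta,\qquad
\eta=\frac{\theta}{4m\Lambda^2},\qquad
\xi=\frac\theta{m\Lambda},\qquad
T=\Big\lceil\frac{2m\ell}{\eta\theta}\Big\rceil .
$$

**Algorithm 1.** Start from $H_j^1=0$ for all $j$. For $t=1,\dots,T$, do the following.

1. Let $\tau_j^t=e^{H_j^t}/D_j$.
2. Choose Hermitian operators $Z_j^t$ with $\|Z_j^t\|\le1$ and
$$
\langle Z_j^t,\Delta_j(\tau^t)\rangle\ge\tfrac14\|\Delta_j(\tau^t)\|_1-\xi. \tag{5}
$$
3. Let $G_m^t=A-\Lambda Z_m^t\otimes I_{C_m}$. For $j<m$, let $G_j^t=\Lambda E_{R_{j+1}}(Z_{j+1}^t)-\Lambda Z_j^t\otimes I_{C_j}$.
4. Set $H_j^{t+1}=H_j^t+\eta G_j^t$.

Output $\bar a=\frac1T\sum_t\langle A,\tau_m^t\rangle$.

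**Proposition 2.** *For any choices satisfying step 2, we have $|\bar a-\mathrm{val}|\le5\theta$.*

*Proof.* Let $\rho\in\mathcal Q$ be optimal. Write $P_t=P(\tau^t)$, and let $\bar P$ be the average of the $P_t$. Note that $\|G_j^t\|\le2\Lambda\le1/\eta$, and that

$$
\operatorname{Tr}\tau_j^t=1+\sum_{i\le j}\operatorname{Tr}\Delta_i(\tau^t)\le1+P_t .
$$

The Golden–Thompson inequality, with $e^x\le1+x+x^2$ for $|x|\le1$, gives

$$
\operatorname{Tr}\tau_j^{t+1}\le\operatorname{Tr}\tau_j^t+\eta\langle G_j^t,\tau_j^t\rangle+4\eta^2\Lambda^2(1+P_t).
$$

Klein's inequality gives

$$
\langle H_j^{T+1},\rho_j\rangle\le\operatorname{Tr}\big(\rho_j\log(D_j\rho_j)\big)+\operatorname{Tr}\tau_j^{T+1}-1 .
$$

We sum these over $t$ and $j$, using $\operatorname{Tr}\tau_j^1=1$ and $H_j^{T+1}=\eta\sum_tG_j^t$. By Theorem 4,

$$
\frac1T\sum_{t,j}\langle G_j^t,\rho_j-\tau_j^t\rangle
\le\frac{2m\ell}{\eta T}+4m\eta\Lambda^2(1+\bar P)\le2\theta+\theta\bar P. \tag{6}
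$$

For every tuple $\tau$, the definition of $G^t$ yields

$$
\sum_j\langle G_j^t,\tau_j\rangle=\langle A,\tau_m\rangle-\Lambda\sum_j\langle Z_j^t,\Delta_j(\tau)\rangle-\Lambda\,\overline{\operatorname{tr}}\,Z_1^t .
$$

Apply this to $\rho$ and to $\tau^t$. By (5), the left-hand side of (6) is at least $\mathrm{val}-\bar a+\Lambda\bar P/4-\theta$.

Let $\beta=2m/\theta$, so that $\Lambda/4-\theta\ge2\beta$. Combining the preceding bounds with Lemma 2, we obtain

$$
\mathrm{val}-3\theta+2\beta\bar P\ \le\ \bar a\ \le\ \mathrm{val}+\theta+\beta\bar P .
$$

Hence $\beta\bar P\le4\theta$, and the claim follows. ∎

### 6.3. Preliminaries on Block Encodings

A unitary circuit *encodes* $X$ if $X$ is its block in which all ancillas start and end in state zero. In particular, $\|X\|\le1$. The verifier's circuit and its inverse give an encoding of $A$.

Encodings are closed under adjoints, products, tensoring with the identity, and linear combinations whose coefficients have absolute sum at most one (Gilyén et al. 2019). They are also closed under $E_R$. Indeed,

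$$
E_R(X)=(I\otimes\langle\Phi|)(X\otimes I_{R'})(I\otimes|\Phi\rangle),
$$

where $\Phi$ is maximally entangled on $RR'$.

We use Theorem 56 in the arXiv version of Gilyén et al. (2019). Given an encoding of a Hermitian $X$ with $a$ ancillas, and a real polynomial $p$ of degree $k$ with $|p|\le1/2$ on $[-1,1]$, it produces an encoding of an operator within $\zeta$ of $p(X)$. The new circuit uses $O(k)$ possibly controlled calls to the given one and its inverse, two more ancillas, and $O((a+1)k)$ other gates. It is constructed in time $\mathrm{poly}(k,\log(1/\zeta))$ beyond the time needed to write it down.

**Lemma 3.** *Let $f:[-1,1]\to[-\frac12,\frac12]$ be efficiently computable and $B$-Lipschitz, with $B\ge1$. From an encoding of a Hermitian $X$, one can construct an encoding of a Hermitian operator within $\zeta$ of $f(X)$. It uses $\mathrm{poly}(B/\zeta)$ calls and $O(1)$ more ancillas.*

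*Proof.* The Bernstein polynomial of $f$ of degree $k$ is bounded by $1/2$ and is within $B/\sqrt k$ of $f$. Apply the cited theorem to it, and take the Hermitian part of the result. ∎

### 6.4. Running Time

**Theorem 5.** *Consider a quantum public-coin protocol of size $n$, with $m$ rounds and answer length $\ell$. For $\epsilon\in(0,1]$, its value can be estimated within $\epsilon$, with probability at least $2/3$, in quantum time*

$$
\mathrm{poly}(n)\cdot\exp\big(O(m^6\ell^2/\epsilon^6)\big).
$$

*Proof.* Take $\theta=\epsilon/10$ and $M=2\Lambda\eta T$. Then $T=O(m^4\ell/\epsilon^4)$ and $M=O(m^2\ell/\epsilon^2)$.

We construct circuits for $t=1,\dots,T$ in turn, and *define* $Z_j^t$ to be the operator that its circuit encodes. All other operators are then defined exactly by Algorithm 1. So it suffices to verify (5).

The operator $H_j^t/M$ is an admissible linear combination of $A$ and of operators obtained from earlier $Z$'s. Apply Lemma 3 to it, with $f(x)=e^{M(x-1)}/2$ and $\zeta=\xi e^{-M}/16$. This encodes $X_j/(2e^M)$ for a Hermitian $X_j$ with $\|X_j-e^{H_j^t}\|\le\xi/8$. Put $X_0=1$ and $H_0^t=0$, and define

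$$
W=E_{C_j}(e^{H_j^t})-e^{H_{j-1}^t}\otimes I_{R_j},
\qquad
\widetilde W=E_{C_j}(X_j)-X_{j-1}\otimes I_{R_j}.
$$

Then $W=D_{j-1}N_j\,\Delta_j(\tau^t)$ and $\|\widetilde W-W\|\le\xi/4$. Moreover, we can encode $\widetilde W/(4e^M)$.

Let $g(x)$ be $x/\xi$ clipped to $[-\frac12,\frac12]$, so that $xg(x)\ge|x|/2-\xi/16$. By Lemma 3 with $f(x)=g(4e^Mx)$, we can encode a Hermitian $Z_j^t$ within $1/4$ of $g(\widetilde W)$. It satisfies

$$
\overline{\operatorname{tr}}(Z_j^tW)
\ge\overline{\operatorname{tr}}(Z_j^t\widetilde W)-\frac\xi4
\ge\frac14\overline{\operatorname{tr}}\,|\widetilde W|-\frac{5\xi}{16}
\ge\frac14\overline{\operatorname{tr}}\,|W|-\xi .
$$

This is (5).

Each new circuit makes $\mathrm{poly}(e^MT/\xi)=e^{O(M)}$ calls to earlier circuits. It adds $O(n+\log T)$ ancillas, and $\mathrm{poly}(n,T)$ gates per call. Adding a control to a circuit costs a constant factor. After $T$ levels, the size is therefore $\mathrm{poly}(n)e^{O(MT)}$.

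Finally, $\langle A,\tau_m^t\rangle=\overline{\operatorname{tr}}(Ae^{H_m^t})$ is within $\theta$ of $\overline{\operatorname{tr}}(AX_m)$. We estimate the latter within $\theta$ by $e^{O(M)}$ Hadamard tests on the encoding of $AX_m/(2e^M)$, with a maximally mixed input. This many tests suffice for all $t$ simultaneously. Compiling into a fixed gate set adds error at most $\theta$, at a polylogarithmic overhead. By Proposition 2, the total error is at most $8\theta\le\epsilon$. ∎

Since $m\le\ell$, the running time is $\mathrm{poly}(n)\exp((\ell/\epsilon)^{O(1)})$. For example, constantly many rounds with $O(\sqrt{\log n})$ answer qubits and a constant gap yield only BQP. So does a five-symbol answer with gap $(\log n)^{-1/6}$.

The bound has the right form in each parameter. An algorithm with time $\mathrm{poly}(n)\exp(\epsilon^{-o(1)})$ for five-symbol answers would decide every PSPACE language in quantum time $\exp(n^{o(1)})$, by Theorem 3. An algorithm with time $\mathrm{poly}(n)\exp(\ell^{o(1)})$ for one round and constant error would do the same, by Corollary 1.

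**Remark 2.** With two symbols, (1) equals $\overline{\operatorname{tr}}\,A_2+\overline{\operatorname{tr}}\,(A_1-A_2)_+$, where $(\cdot)_+$ denotes the positive part. By Lemma 3, this can be estimated in time $\mathrm{poly}(n/\epsilon)$. So the alphabet in Theorem 3 cannot be reduced to two symbols unless BQP = PSPACE.

## 7. Conclusions and Future Research

We showed that one round of EPR pairs and an answer of three classical bits characterize PSPACE at inverse-polynomial gap. This determines the classes qc-QAM, qq-QAM and QIP(2). We then extended the dilatable global entropy to quantum provers, and showed that the value of a quantum public-coin protocol can be estimated in time exponential only in a polynomial of $\ell/\epsilon$. Both results replace a round-by-round description of the prover by a global one, at a cost that is polynomial in the number of rounds.

We have not determined the power of answers with three or four symbols. It also remains open whether answers of length $O(\log n)$ at constant gap yield only BQP, and how Theorem 5 changes when the questions may be arbitrary quantum states.
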